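# Non-uniqueness for the defocusing nonlinear Schrödinger equation at every supercritical regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the defocusing equation $i\partial_tu+\Delta u=|u|^{p-1}u$ on $\mathbb R^d$ and on rectangular tori, with $d\ge3$ and $p\ge3$ odd. We construct initial data that admit a continuum of solutions, all continuous in $H^s$ for every $s$ below the scaling exponent $s_c$. Such data are dense in $H^s$. Hence the known unconditional uniqueness theorems at and above $s_c$ are sharp. In every energy-supercritical case, the solutions are continuous in the energy space and conserve mass and energy, so finite-energy solutions are not unique. The proof rests on the construction of a linearly unstable self-similar solution.

## 1. Introduction

Let $M$ be $\mathbb R^d$ or a rectangular torus, rational or not. Throughout, $d\ge3$ and $p\ge3$ is an odd integer. We study

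$$(i\partial_t+\Delta)u=F(u):=|u|^{p-1}u,\qquad u(0)=u_0. \tag{1.1}$$

Put

$$\alpha=\frac2{p-1},\qquad s_c=\frac d2-\alpha,\qquad s_e=\frac d2-\frac dp,\qquad E(u)=\int_M\frac{|\nabla u|^2}2+\frac{|u|^{p+1}}{p+1}.$$

Here $s_c\in[\frac12,\frac d2)$ is the scaling exponent and $H^{s_e}\subset L^p$. We have $s_e<s_c$, except that $s_e=s_c$ when $d=p=3$.

### Known results

**Unconditional uniqueness.** Following Kato [16], one asks for which $s$ distributional solutions are unique in the whole class $C([0,T];H^s)$. Kishimoto [18] identifies $\max(s_c,s_e)$ as the natural threshold. On the square torus he proved uniqueness for all $s>s_c$ when $(d,p)\ne(3,3)$; see also Herr–Sohinger [12].

For cubic and quintic equations the endpoint $s=s_c$ is due to Chen–Holmer [4], Chen–Shen–Zhang [6] and, for $d=p=3$, Luo–Zheng [19].

Below $s_c$, continuous dependence is known to fail (Christ–Colliander–Tao [8]), but this does not decide uniqueness. The non-uniqueness results of Christ [7] and Peng [23] concern generalized solutions of the one-dimensional cubic equation below the embedding threshold $s_e$.

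**Finite-energy solutions.** For every $p$, data in $H^1\cap L^{p+1}$ have global weak solutions satisfying the energy inequality. On $\mathbb R^d$ these are unique if $s_c<1$ (Ginibre–Velo [10]). Chen–Holmer–Shen [5] proved uniqueness for $s_c=1$ on $\mathbb R^d$ and $\mathbb T^d$, $d=3,4$.

For $s_c>1$, uniqueness has been a long-standing open problem. Struwe [25] proved weak–strong uniqueness. Merle–Raphaël–Rodnianski–Szeftel [21] showed that smooth solutions can blow up.

### New results

We show that uniqueness fails in both settings. Let $\chi$ be any real, smooth, compactly supported function equal to $1$ near $0$. On a torus, we take it supported in the interior of the fundamental cell centred at $0$.

**Theorem 1.** *There are $c_*>0$ and $\gamma>0$, depending only on $d$ and $p$, with the following property. Let $\psi\in\bigcap_sH^s(M)$ and*

$$u_0=\psi+c_*\,\chi(x)\,|x|^{-\alpha-i\gamma}.$$

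*For every sufficiently small $T>0$, (1.1) has a continuum of distinct distributional solutions in*

$$L^\infty([0,T];B^{s_c}_{2,\infty})\ \cap\ L^{p+1}([0,T]\times M)\ \cap\ \bigcap_{s<s_c}C([0,T];H^s).$$

*They all conserve the $L^2$ norm. If $s_c>1$, they belong to $C([0,T];H^1\cap L^{p+1})$ and conserve $E$.*

Replacing $\chi$ by $\chi(\cdot/\delta)$ makes the singular term $O(\delta^{s_c-s})$ in $H^s$ for $0\le s<s_c$. Together with the uniqueness theorems quoted above, this gives the following.

**Corollary 2.**

1. *For $0\le s<s_c$, uniqueness in $C_tH^s$ fails for a dense set of data in $H^s(M)$.*
2. *On the square torus, unconditional uniqueness holds for $s>s_c$ and fails for $s<s_c$. For $p=3,5$ it holds if and only if $s\ge s_c$.*
3. *If $p>1+\frac4{d-2}$, then a dense set of data in $H^1\cap L^{p+1}(M)$ admit a continuum of local solutions that are continuous in this space and conserve mass and energy. This includes data of arbitrarily small mass and energy.*

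The solutions in part 3 extend to global weak solutions with the energy inequality, so those are not unique either. For $s\ge s_e$ our solutions lie in $C_tL^p$, exactly as in [18]. We do not treat $d\le2$ or the focusing sign.

The main step is the next theorem. Write

$$F'(z)h=\tfrac{p+1}2|z|^{p-1}h+\tfrac{p-1}2|z|^{p-3}z^2\bar h,\qquad \rho=(t+|x|^2)^{1/2},\qquad m=\lfloor s_c\rfloor+1.$$

Note that $F'(z)$ is only real-linear.

**Theorem 3.** *There are $\gamma>0$, $\sigma\ge1$, $c_*\in\mathbb C$ and smooth functions $Q,\Psi$ on $\mathbb R^d$, with $0\ne\Psi\in H^m$, such that the following hold with $\zeta=\alpha+i\gamma$.*

*(a) The function $U=t^{-\zeta/2}Q(x/\sqrt t)$ solves $(i\partial_t+\Delta)U=F(U)$ for $t>0$. It tends to $c_*|x|^{-\zeta}$ for $x\neq0$ as $t\downarrow0$, and*

$$|\nabla^jU|\lesssim_j\rho^{-\alpha-j}(\rho^2/t)^{(j-s_c)_+}\qquad(j\ge0).\tag{1.2}$$

*(b) The function $\phi_*=t^{\sigma-\zeta/2}\Psi(x/\sqrt t)$ solves $(i\partial_t+\Delta)\phi_*=F'(U)\phi_*$.*

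### Method

Deducing non-uniqueness from an unstable self-similar solution is the scheme of Jia–Šverák [15]. It was carried out for forced fluid equations by Vishik [26] and Albritton–Brué–Colombo [1], and the latter authors also glued such solutions into tori. Small self-similar solutions of (1.1) were constructed by Cazenave–Weissler [3].

Our equation has no force, and the instability comes from the chirp $|x|^{-i\gamma}$. For large $\gamma$, the core of $Q$ is close to a radial standing wave of infinite mass. On a wide shell, such a wave can resemble a one-dimensional periodic wave, and this suggests a transverse instability like that of dark solitons (cf. [24]). We prove it using Sturm oscillation theory and a sign change of an Evans function (cf. [22]).

Sections 2 and 3 prove Theorem 3. Sections 4–7 localize $U$. On a torus, its radiation wraps around infinitely often in any time interval $(0,T)$ and is not small in the critical norm. We control it with the spaces and bilinear estimate of Herr–Tataru–Tzvetkov [13] and an extinction argument in the spirit of Ionescu–Pausader [14].

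Below, $c>0$ is a small exponent that may change from line to line. Implicit constants never depend on $t,\tau,T$ or on frequencies.

## 2. Standing waves and their phase shifts

For $0\le a<1$, let $\Phi_a$ be the real solution of

$$\Phi''+\tfrac{d-1}r\Phi'+\Phi=\Phi^p,\qquad\Phi(0)=a,\quad\Phi'(0)=0.$$

These solutions were studied in [20]. The quantity

$$\mathcal E=\tfrac12\Phi'^2+\tfrac12\Phi^2-\tfrac1{p+1}\Phi^{p+1}$$

is nonincreasing, so $\Phi_a$ is global and $|\Phi_a|\le a$. Moreover,

$$|\Phi_a|+|\Phi_a'|\lesssim\langle r\rangle^{-(d-1)/2},\quad\text{locally uniformly in }a\in[0,1).\tag{2.1}$$

Indeed, $\tilde{\mathcal E}=\mathcal E+\frac{d-1}{2r}\Phi\Phi'$ is comparable to $\Phi'^2+\Phi^2$ for large $r$, and

$$\tilde{\mathcal E}'=-\tfrac{d-1}{2r}(\Phi'^2+\Phi^2-\Phi^{p+1})+O(r^{-2}\tilde{\mathcal E}).$$

This first gives $\tilde{\mathcal E}\lesssim r^{-c}$. Then it gives $\tilde{\mathcal E}'=(-\frac{d-1}r+O(r^{-1-c}))\tilde{\mathcal E}$, which proves (2.1).

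For an integer $\ell\ge0$ set $n=\ell+\frac{d-1}2$ and $\nu_\ell=n(n-1)$. The operator $F'(\Phi_a)$ multiplies real parts by $V_+=p\Phi_a^{p-1}$ and imaginary parts by $V_-=\Phi_a^{p-1}$. Let $f_\pm$ solve

$$-f_\pm''+(\nu_\ell r^{-2}-1+V_\pm)f_\pm=0,\qquad f_\pm=r^n(1+O(r^2))\ \text{ as }r\to0.\tag{2.2}$$

Write $f_\pm=A_\pm\sin\theta_\pm$ and $f_\pm'=A_\pm\cos\theta_\pm$, with $A_\pm>0$ and $\theta_\pm(0+)=0$. Then

$$\theta_\pm'=1-(\nu_\ell r^{-2}+V_\pm)\sin^2\theta_\pm,\qquad(\log A_\pm)'=(\nu_\ell r^{-2}+V_\pm)\sin\theta_\pm\cos\theta_\pm.$$

By (2.1), $V_\pm=O(r^{-2})$. So $\log A_\pm$ and $\theta_\pm-r$ converge as $r\to\infty$, locally uniformly in $a$. In particular,

$$\Theta(a,\ell)=\lim_{r\to\infty}(\theta_--\theta_+)$$

is continuous in $a$, and $\Theta(0,\ell)=0$.

**Lemma 4.** *There are $a\in(0,1)$ and $\ell$ with $\Theta(a,\ell)=\pi$.*

*Proof.* By continuity it suffices to achieve $\Theta\ge\pi$.

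The Wronskian $f_+'f_--f_+f_-'=A_+A_-\sin(\theta_--\theta_+)$ vanishes at $0$ and has derivative $(V_+-V_-)f_+f_-$. Hence $\theta_-\ge\theta_+$ near $0$. By comparison for scalar ODEs, any inequality $\theta_-\ge\theta_++k\pi$ with $k\in\mathbb Z$ persists for larger $r$. Also, $\theta_\pm$ cross multiples of $\pi$ only upwards.

It is therefore enough to find a compact interval on which $f_-$ has at least four zeros and $f_+$ has at most one. On such an interval, $\theta_-$ increases by at least $3\pi$ and $\theta_+$ by at most $2\pi$.

Let $a_j\uparrow1$. Choose $R_j$ at which the energy $\mathcal E$ of $\Phi_{a_j}$ equals $\frac12(\frac12-\frac1{p+1})$. Since $\Phi_{a_j}\to1$ in $C^1_{\rm loc}$, we have $R_j\to\infty$. Along a subsequence, $\Phi_{a_j}(R_j+\cdot)$ converges in $C^1_{\rm loc}$ to a solution of $\varphi''+\varphi=\varphi^p$ with that energy and with $|\varphi|\le1$. Thus $\varphi$ is periodic and nonzero, and $\max|\varphi|<1$.

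Let $\Lambda_\pm$ be the bottoms of the spectra on $L^2(\mathbb R)$ of

$$H_+=-\partial^2-1+p\varphi^{p-1},\qquad H_-=-\partial^2-1+\varphi^{p-1}.$$

These are the lowest periodic eigenvalues, so $\Lambda_-<\Lambda_+$ and $\Lambda_-<0$. Choose $b>0$ with $\Lambda_-<-b^2<\Lambda_+$.

The form of $H_++b^2$ is strictly positive. The form of $H_-+b^2$ is negative on some test function. It is therefore negative on four periodic translates of that function, supported in disjoint open subintervals of a compact interval $J$.

Take $\ell_j=\lfloor bR_j\rfloor$. After translation by $R_j$, the potentials in (2.2) converge uniformly on $J$ to those of $H_\pm+b^2$. Both sign conditions therefore persist for large $j$. By Sturm's theorem, $f_-$ vanishes in each of the four subintervals of $R_j+J$, while $f_+$ cannot vanish twice in $R_j+J$. ∎

Fix $a$ and $\ell$ as in Lemma 4.

## 3. Proof of Theorem 3

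The function $U=t^{-\zeta/2}Q(x/\sqrt t)$ solves the equation exactly when

$$\Delta Q-\tfrac i2(y\cdot\nabla Q+\zeta Q)=F(Q).\tag{3.1}$$

Set $\gamma=1/(2\varepsilon)$ and

$$Q(y)=(4\varepsilon)^{-\alpha/2}e^{i|y|^2/8}\,\Phi^\varepsilon(r),\qquad r=\frac{|y|}{2\sqrt\varepsilon}.$$

Then (3.1) becomes

$$\Phi''+\tfrac{d-1}r\Phi'+(1+\varepsilon^2r^2+2i\varepsilon s_c)\Phi=F(\Phi).\tag{3.2}$$

Let $\Phi^\varepsilon$ be the solution with $\Phi^\varepsilon(0)=a$ and $(\Phi^\varepsilon)'(0)=0$. Thus $\Phi^0=\Phi_a$.

Next let $\sigma$ be real and let $\mathcal Y_\ell$ be a real spherical harmonic of degree $\ell$. Put

$$\Psi(y)=e^{i|y|^2/8}\,r^{-(d-1)/2}f(r)\,\mathcal Y_\ell(y/|y|).\tag{3.3}$$

The same computation, with $\zeta-2\sigma$ in place of $\zeta$, turns the equation in (b) into

$$f''+(1+\varepsilon^2r^2+i\mu-\nu_\ell r^{-2})f=\lambda F'(\Phi^\varepsilon)f,\tag{3.4}$$

with $\lambda=1$ and $\mu=2\varepsilon(s_c+2\sigma)$. We study (3.4) for all $\mu\ge0$ and $\lambda\in[0,1]$.

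### Step 1. A uniform WKB basis

Using principal roots, define

$$\kappa=(1+\varepsilon^2r^2+i\mu)^{1/2},\qquad e_\pm=\kappa^{-1/2}\exp\Big(\pm i\int_0^r\kappa\Big).$$

Then $e_\pm''+(\kappa^2-\mathfrak q)e_\pm=0$, where

$$\mathfrak q=\frac5{16}\Big(\frac{(\kappa^2)'}{\kappa^2}\Big)^2-\frac{(\kappa^2)''}{4\kappa^2},\qquad|\mathfrak q|\le2r^{-2}.$$

The kernel for variation of constants is

$$G(r,r')=\tfrac1{2i}\big(e_+(r)e_-(r')-e_-(r)e_+(r')\big).$$

Since $|e_+e_-|\le1$ and $|e_+/e_-|$ is nonincreasing,

$$|G(r,r')|\le\Big|\frac{e_-(r)}{e_-(r')}\Big|\quad(r'\le r),\qquad|G(r,r')|\le\Big|\frac{e_+(r)}{e_+(r')}\Big|\quad(r'\ge r).\tag{3.5}$$

### Step 2. The profile is global

We claim that for some $\varepsilon_0\in(0,1)$, $\Phi^\varepsilon$ is global and

$$|\Phi^\varepsilon(r)|\le C\langle r\rangle^{-\alpha}\qquad(0\le\varepsilon\le\varepsilon_0).\tag{3.6}$$

Take $\mu=2\varepsilon s_c$. Then $\operatorname{Im}\kappa\le\varepsilon s_c/\langle\varepsilon r\rangle$, so $|e_-|\lesssim\langle\varepsilon r\rangle^{s_c-1/2}$. Since $s_c\ge\frac12$, it follows that $r^{-(d-1)/2}|e_-|\lesssim r^{-\alpha}$ for $r\ge1$.

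For $r\ge R\ge1$, the function $f=r^{(d-1)/2}\Phi^\varepsilon$ satisfies

$$f=b_+e_++b_-e_-+\int_R^rG(r,r')\big(\nu_0r'^{-2}-\mathfrak q+|\Phi^\varepsilon|^{p-1}\big)f\,dr',$$

where $b_\pm$ are determined by the Cauchy data at $R$. Hence $h=|f/e_-|$ obeys

$$h(r)\le|b_+|+|b_-|+C\int_R^r(h+h^p)\,r'^{-2}\,dr'.$$

When $\varepsilon=0$, (2.1) gives $|b_+|+|b_-|\le K$ with $K$ independent of $R$. Fix $R$ large in terms of $K$. For small $\varepsilon$, continuous dependence gives existence on $[0,R]$ and $|b_+|+|b_-|\le K+1$. A continuity argument then gives $h\le K+2$ on $[R,\infty)$. This proves (3.6).

### Step 3. An Evans function

For $z\in\mathbb C$, equation (3.4) has a unique *regular solution* $f=r^ng$ with $g(0)=z$ and $g'(0)=0$. Indeed, $g$ solves a radial equation with smooth coefficients in dimension $d+2\ell$.

It also has an *outgoing solution*, with $f/e_+\to z$ at infinity. This is defined for $r\ge1$ by

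$$f=ze_+-\int_r^\infty G(r,r')\big(\nu_\ell r'^{-2}-\mathfrak q+\lambda F'(\Phi^\varepsilon)\big)f\,dr'.$$

By (3.5) and (3.6), this is a Volterra equation for $f/e_+$ whose kernel is bounded by $Cr'^{-2}$, uniformly in all parameters. Its Neumann series converges uniformly, and

$$|f|\lesssim|ze_+|,\qquad|f'|\lesssim|z\kappa e_+|.$$

Both solutions are real-linear in $z$. Their Cauchy data at $r=1$ are continuous in $(\varepsilon,\mu,\lambda)\in[0,\varepsilon_0]\times[0,\infty)\times[0,1]$. For the outgoing solution this follows from dominated convergence.

Let $D(\varepsilon,\mu,\lambda)$ be the real $4\times4$ determinant whose columns are the vectors $(\operatorname{Re}f,\operatorname{Im}f,\operatorname{Re}f',\operatorname{Im}f')$ of the regular solutions with $z=1,i$, followed by those of the outgoing solutions with $z=1,i$. It is continuous, and it is independent of $r$ by Liouville's formula. It vanishes exactly when some nonzero solution is both regular and outgoing.

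We compute $D(0,0,1)$ by letting $r\to\infty$. By Lemma 4, for some $\delta$ the four solutions are asymptotic, together with their derivatives, to

$$A_+(\infty)\sin(r+\delta),\qquad-iA_-(\infty)\sin(r+\delta),\qquad e^{ir},\qquad ie^{ir}.$$

The determinant formed from $g,ig,h,ih$ equals $|gh'-g'h|^2$. This is $1$ for $g=\sin(r+\delta)$ and $h=e^{ir}$. Therefore

$$D(0,0,1)=-A_+(\infty)A_-(\infty)<0.$$

For $\lambda=0$ the regular solutions are $f$ and $if$ with $f$ real, and the same computation gives $D(0,0,0)>0$.

Suppose now that $D(0,\mu,\lambda)=0$ with $\mu>0$. The corresponding solution decays exponentially. Multiply (3.4) by $\bar f$, integrate, and take imaginary parts. Since $|\Phi_a|\le1$, we get

$$\mu\int|f|^2\le\lambda p\int|f|^2.$$

So $D(0,2p\lambda,\lambda)\ne0$ for $0\le\lambda\le1$, and hence $D(0,2p,1)>0$.

Choose $\mu_0\in(0,2p)$ with $D(0,\mu_0,1)<0$. For all small $\varepsilon>0$, the function $D(\varepsilon,\cdot,1)$ changes sign on $[\mu_0,2p]$, so it has a zero $\mu$ there. Fix $\varepsilon$ so small that

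$$\sigma=\frac{\mu}{4\varepsilon}-\frac{s_c}2\ge1.$$

Formula (3.3) now gives a nonzero solution $\Psi$, which is smooth by elliptic regularity. Since $\operatorname{Im}\kappa=\mu/(2\varepsilon r)+O(r^{-3})$,

$$|\Psi(y)|\lesssim\langle y\rangle^{-d/2-s_c-2\sigma}.\tag{3.7}$$

### Step 4. Derivatives and initial data

Regard $Q$ as a function of $\xi=|y|^2/4\ge1$. We claim that

$$|\partial_\xi^jQ|\lesssim_j\xi^{-\alpha/2-\min(j,s_c)}.\tag{3.8}$$

Put $g=\partial_\xi^jQ$ and $b=j+\zeta/2$. Differentiating (3.1) gives

$$\xi g''+(\tfrac d2+j-i\xi)g'-ibg=\partial_\xi^jF(Q).\tag{3.9}$$

We first prove (3.8) by induction with $s'=s_c-\frac14$ in place of $s_c$. The case $j=0$ is (3.6). If the bound holds up to order $j$, then $|\partial_\xi^jF(Q)|\lesssim\xi^{-1-\alpha/2-\min(j,s')}$. So $H=g'+bg/\xi$ satisfies

$$H'=\Big(i-\frac{d-\zeta}{2\xi}\Big)H+O\big(\xi^{-2-\alpha/2-\min(j,s')}\big).\tag{3.10}$$

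As $\operatorname{Re}(d-\zeta)/2=\alpha/2+s_c$, we obtain

$$\xi^{\alpha/2+s_c}|H|\lesssim1+\int_1^\xi\eta^{s_c-2-\min(j,s')}\,d\eta.$$

This closes the induction. It also gives (3.8) itself at order $j+1$, unless $j+1=s_c$. In that case use $|g'|\lesssim|g''|+\xi^{-1}(|g|+|\partial_\xi^jF(Q)|)$, which follows from (3.9), together with (3.8) at order $j+2$.

The chain rule turns (3.8) into $|\nabla^jQ|\lesssim\langle y\rangle^{-\alpha-j+2(j-s_c)_+}$, which is (1.2).

For $j=0$ we have $|H|\lesssim\xi^{-\alpha/2-1/2}$, and (3.10) gives $\big(\xi^{\zeta/2}(Q+iH)\big)'=O(\xi^{-3/2})$. Thus $\xi^{\zeta/2}Q$ converges as $\xi\to\infty$. This means that $U\to c_*|x|^{-\zeta}$ for some $c_*$.

Finally, apply interior elliptic estimates to $\Psi$ on balls of radius $1/\langle y\rangle$. After rescaling, the coefficients are bounded in every $C^j$, because $|\nabla^jQ|\lesssim\langle y\rangle^j$. So (3.7) yields $|\nabla^j\Psi|\lesssim\langle y\rangle^{j-d/2-s_c-2\sigma}$. Since $m<s_c+2\sigma$, we have $\Psi\in H^m$. ∎

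## 4. The linearized equation on $\mathbb R^d$

Let $\dot B=\dot B^{s_c}_{2,\infty}(\mathbb R^d)$ and $B=B^{s_c}_{2,\infty}(M)$, with their dyadic norms. Fix $s_\pm=s_c\pm\delta_0$, where $\delta_0>0$ is so small that $s_->0$ and $s_+<\min(m,d/2)$.

The spaces $\dot B$ and $B$ are real interpolation spaces between the corresponding Sobolev spaces of orders $s_\pm$. Multiplication by a cutoff such as $\chi$ maps $\dot H^{s_\pm}(\mathbb R^d)$ to $H^{s_\pm}(M)$ and conversely. Hence it also maps $\dot B$ to $B$ and conversely. Continuity in time and time integrals of $\dot B$-valued functions are understood in $\dot H^{s_-}+\dot H^{s_+}$.

Put $V(t)=F'(U(t))$.

**Lemma 5.** *On $\dot H^{s_\pm}$ and on $\dot B$ we have $\|V(t)\|\lesssim t^{-1}$. For fixed $\chi_1\in C_c^\infty(\mathbb R^d\setminus\{0\})$ and $t\le1$, we have $\|\chi_1V(t)\|\lesssim t^{-1+c}$.*

*Proof.* By (1.2), the coefficients of $V$ are $O(\rho^{-2})$, and their derivatives of order $j\le m$ are $O(t^{-1}\rho^{-j})$. Use a dyadic partition of unity in $x/\sqrt t$ to write $V=\sum_{L\ge1}V_L$, with $\rho\sim L\sqrt t$ on the support of $V_L$.

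Rescale $V_L$ to a ball of unit size. Its coefficients are then $O(t^{-1}L^{-2})$ in $C^0$ and $O(t^{-1})$ in $C^m$. Interpolate between $L^2$ and $H^m$, and use $\dot H^{s_\pm}\subset H^{s_\pm}_{\rm loc}$. Since multiplier norms on homogeneous spaces are dilation invariant, we get

$$\|V_L(t)\|\lesssim t^{-1}L^{-c}.\tag{4.1}$$

Now sum over $L$. Only $L\gtrsim t^{-1/2}$ contribute to $\chi_1V$. ∎

**Proposition 6.** *For all but countably many $\beta>0$, and all $T\le1$, there is a real-linear map $f\mapsto\phi$ such that $(i\partial_t+\Delta)\phi=V\phi+f$ on $(0,T]$ and*

$$\sup_{0<t\le T}t^{-\beta}\|\phi(t)\|_{\dot B}\le C_\beta\sup_{0<t\le T}t^{1-\beta}\|f(t)\|_{\dot B}.$$

*Proof.* By Lemma 5 and Picard iteration, the homogeneous equation has a real-linear propagator $\mathcal T(t,t')$. It is uniformly bounded on $\dot H^{s_\pm}$ and $\dot B$ for $1\le t/t'\le4$.

The map $Jg=2^\zeta g(2\,\cdot)$ is an isometry of $\dot B$. Self-similarity gives $J\mathcal T(4t,4t')=\mathcal T(t,t')J$. Define

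$$\mathcal M=J\mathcal T(4,1)=Je^{3i\Delta}+J\sum_L\mathcal K_L,\qquad\mathcal K_L=-i\int_1^4e^{i(4-t)\Delta}V_L(t)\mathcal T(t,1)\,dt.$$

The series converges in operator norm by (4.1).

Each $\mathcal K_L$ is compact on $\dot B$. To see this, use the dual local smoothing estimate [9]: for $g$ supported in a fixed ball,

$$\Big\|\int_1^4e^{-it\Delta}g\,dt\Big\|_{H^{s+1/2}}\lesssim\|g\|_{L^2_tH^s}.$$

It shows that $\mathcal K_L$ maps $\dot B$ to $H^{s_c+1/4}$. So $\mathcal K_L$ is the norm limit of its smooth truncations to bounded frequencies. Because $V_L$ has compact support, each truncation maps the unit ball to a bounded set of Schwartz functions, and is therefore compact.

Thus $\mathcal M$ is an isometry plus a compact operator. Apply the analytic Fredholm theorem in the complexification of the real Banach space $\dot B$. It shows that the spectrum of $\mathcal M$ is discrete in $\{|z|>1\}$.

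Take any $\beta>0$ such that the circle $|z|=4^\beta$ misses the spectrum. Let $\Pi_<$ and $\Pi_>$ be the Riesz projections for the inside and outside of this circle. They preserve the real space.

Extend $f$ by zero for $t>T$. For $k\in\mathbb Z$ set

$$f_k=J^{k+1}\int_{4^k}^{4^{k+1}}\mathcal T(4^{k+1},t)(-if(t))\,dt,\qquad\phi_k=\sum_{j<k}\mathcal M^{k-1-j}\Pi_<f_j-\sum_{j\ge k}\mathcal M^{k-1-j}\Pi_>f_j.$$

If $\|f(t)\|_{\dot B}\le t^{\beta-1}$, then $\|f_k\|\lesssim4^{k\beta}$, and hence $\|\phi_k\|\lesssim4^{k\beta}$. Also $\phi_{k+1}=\mathcal M\phi_k+f_k$. So the solutions on $[4^k,4^{k+1}]$ with $\phi(4^k)=J^{-k}\phi_k$ fit together and obey the required bound. ∎

## 5. Critical function spaces

Let $P_{\le N}$, for $N=1,2,4,\dots$, be smooth frequency cutoffs on $M$ of product type. Put $P_1=P_{\le1}$ and $P_N=P_{\le N}-P_{\le N/2}$.

For an interval $I$ with $|I|\le1$, we use the space of [13]. For right-continuous functions set

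$$\|g\|_{\mathsf V^2}^2=\sup_{t_0<\dots<t_k\text{ in }I}\Big(\|g(t_0)\|_2^2+\sum_j\|g(t_{j+1})-g(t_j)\|_2^2\Big),\qquad\|u\|_{Y(I)}^2=\sum_{z\in\mathbb Z^d}\|e^{-it\Delta}\Pi_zu\|^2_{\mathsf V^2},$$

where $\Pi_z$ projects onto frequencies in $z+[0,1)^d$. For $t_0\in I$ we have

$$\|u\|_{L^\infty L^2}\le\|e^{-it\Delta}u\|_{\mathsf V^2}\le\|u\|_Y\lesssim\|u(t_0)\|_2+\|(i\partial_t+\Delta)u\|_{L^1L^2}.\tag{5.1}$$

Testing against step functions in each unit frequency cube shows that, for $f\in L^1L^2$,

$$\Big\|\int_{\inf I}^te^{i(t-t')\Delta}f\,dt'\Big\|_Y\lesssim\sup_{\|g\|_Y\le1}\Big|\iint f\bar g\Big|.\tag{5.2}$$

We use two published results.

**Atomic decomposition** ([11, §2]). Let $\mathsf U^q$ be the atomic space generated by $L^2$-valued step functions whose values have $\ell^q$ norm one. For $q>2$ we have $\mathsf V^2\subset\mathsf U^q$. Moreover, for any $L\ge1$, a function of $\mathsf V^2$ norm one is a sum $g_1+g_2$ with $\|g_1\|_{\mathsf U^2}\lesssim L$ and $\|g_2\|_{\mathsf U^q}\lesssim e^{-L}$.

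**Strichartz estimate.** Let $q>q_*:=2(d+2)/d$. If $g$ has frequencies in a cube of side $A\ge1$, then

$$\|e^{it\Delta}g\|_{L^q(I\times M)}\lesssim A^{\frac d2-\frac{d+2}q}\|g\|_2.\tag{5.3}$$

This is classical on $\mathbb R^d$. On tori it is due to Killip–Vişan [17, Theorem 1.1], building on Bourgain–Demeter [2]. It extends to $e^{it\Delta}\mathsf U^q$ by summing over atoms, and hence to $Y$. Note that $q_*<4$.

The next lemma and its proof follow [13].

**Lemma 7.** *There is $\delta\in(0,1)$ with the following property. Suppose $1\le A\le N$ and $|I|\le\tau\le1$. If $u$ has frequencies $\langle\xi\rangle\sim N$ and $v$ has frequencies $|\xi|\lesssim A$, then*

$$\|uv\|_{L^2(I\times M)}\lesssim A^{\frac{d-2}2}\,\Gamma(A,N)^\delta\,\|u\|_Y\|v\|_Y,\qquad\Gamma(A,N)=\min\Big(\frac AN+\frac1A,\ A\sqrt\tau\Big).$$

*Proof.* Bernstein's inequality gives the constant $\sqrt\tau A^{d/2}$. It remains to gain a power of $A/N+1/A$.

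By spatial orthogonality and the $\ell^2$ structure of $Y$, we may assume that the frequencies of $u$ lie in one cube of side $\sim A$, with centre $\xi_0$. Estimate (5.3) with $q=4$ gives the constant $A^{(d-2)/2}$ on $\mathsf U^4\times\mathsf U^4$. So we may assume $A\ll N$.

First let $u$ and $v$ be free solutions. Cut the cube into slabs orthogonal to $\xi_0$, of width $w=\max(A^2/N,1)$. The product of $v$ with the part of $u$ in the $k$-th slab has time frequencies $-|\xi_0|^2-2k|\xi_0|w+O(Nw)$. These products are almost orthogonal after multiplication by a Schwartz function of $t$ that has compact Fourier support and is at least $1$ on $I$.

On a slab, the $L^2\to L^\infty$ constant is $O((wA^{d-1})^{1/2})$. Interpolating with (5.3) for some $q\in(q_*,4)$ improves the $L^4$ bound by $(w/A)^c$. This proves the estimate for free solutions, and hence on $\mathsf U^2\times\mathsf U^2$.

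The atomic decomposition now gives the constant $A^{(d-2)/2}\big(L^2(w/A)^c+Le^{-L}\big)$ on $\mathsf V^2\times\mathsf V^2$. Take $L=1+\log(A/w)$. ∎

Define

$$\|u\|_{S(I)}=\sup_NN^{s_c}\|P_Nu\|_{Y(I)},\qquad\|f\|_{S'(I)}=\sup_N\sup_{\|g\|_{Y(I)}\le1}N^{s_c}\Big|\iint f\,\overline{P_Ng}\Big|.$$

Then $\|u\|_{L^\infty B}\lesssim\|u\|_S$ and $\|f\|_{S'}\lesssim|I|\,\|f\|_{L^\infty B}$. By (5.3) and Bernstein's inequality,

$$\|P_Nu\|_{L^q(I\times M)}\lesssim N^{\alpha-(d+2)/q}\|u\|_S\qquad(q_*<q\le\infty).\tag{5.4}$$

Hence $S\subset L^q_{t,x}$ for $2\le q<(d+2)/\alpha$. This range contains $p+1$, which justifies the dyadic expansions of products below.

For $0<\tau\le1$ put $I_\tau=[\tau/2,\tau]$ and

$$\|u\|_{Z_\tau}=\sup_{N\ge\tau^{-1/4}}N^{-\alpha}\|P_Nu\|_{L^\infty(I_\tau\times M)}\lesssim\|u\|_{S(I_\tau)}.$$

**Lemma 8.** *Suppose $\|u_j\|_{S(I_\tau)}\le1$ for $1\le j\le p$, and $\|u_j\|_{Z_\tau}\le\eta$ for at least one $j$. Let each $\tilde u_j$ be $u_j$ or $\bar u_j$. Then*

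$$\|\tilde u_1\cdots\tilde u_p\|_{S'(I_\tau)}\lesssim(\tau+\eta)^c.$$

*Proof.* We may assume $\eta\lesssim1$. For $\|g\|_Y\le1$ consider

$$\mathcal A=N_0^{s_c}\Big|\iint\overline{P_{N_0}g}\,\prod_jP_{N_j}\tilde u_j\Big|,$$

labelled so that $N_1\ge\dots\ge N_p$. It vanishes unless $N_0\lesssim N_1$ and either $N_0\sim N_1$ or $N_2\sim N_1$.

Apply Lemma 7 to the pairs $(u_1,u_3)$ and $(g,u_2)$, and put the other factors in $L^\infty$. Since $(N_2N_3)^{\alpha-1}\le N_3^{-(p-3)\alpha}$, we obtain

$$\mathcal A\lesssim\mathfrak m:=\Big(\frac{N_0}{N_1}\Big)^{s_c}\Big(\frac{N_2}{N_1}+\frac1{N_2}\Big)^\delta\Gamma(N_3,N_1)^\delta\prod_{j\ge4}\Big(\frac{N_j}{N_3}\Big)^\alpha.$$

The sum of $\mathfrak m^{1/2}$ over $N_1,\dots,N_p$ is bounded uniformly in $N_0$. So it suffices to show that each $\mathcal A$ is $O((\tau+\eta)^c)$.

Put $K=N_1/N_p$. Since $\Gamma(N_3,N_1)\le N_3/N_1+\tau^{1/4}$, we have

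$$\mathcal A\lesssim K^{-c}+\tau^c.$$

We also have $\mathcal A\lesssim K^C(\tau+\eta)^c$, for the following reasons.

- If $N_p<\tau^{-1/4}$, then $\Gamma(N_3,N_1)\le K\tau^{1/4}$.
- If $N_p\ge\tau^{-1/4}$, put $g,u_1,u_2,u_3$ in $L^4$ and the other factors in $L^\infty$. The powers of the frequencies given by (5.3) and (5.4) add up to zero, so they contribute at most $K^C$. The factor with small $Z_\tau$ norm gains $\eta^c$, by interpolation between $L^\infty$ and $L^q$ with $q_*<q<4$.

Use the second bound when $K$ is at most a small negative power of $\tau+\eta$, and the first bound otherwise. ∎

From now on put

$$v=\chi U,\qquad W=F'(v)=\chi^{p-1}V.$$

By Lemma 5, $W(t)$ has norm $O(t^{-1})$ on $H^{s_\pm}(M)$, on $B$, and from $B$ to $\dot B$.

**Lemma 9.** *If $N^{s_c}\|P_Nh(t)\|_2\le\min(1,N\tau)$ for all $N$ and all $t\in I_\tau$, then $\|Wh\|_{S'(I_\tau)}\lesssim\tau^c$.*

*Proof.* We may assume $\tau$ is small. Let $\|g\|_Y\le1$ and

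$$a_{N,L}=N^{s_c}\Big|\iint(WP_Lh)\,\overline{P_Ng}\Big|.$$

The bounds on $H^{s_\pm}$ give

$$a_{N,L}\lesssim\min(N/L,L/N)^{\delta_0}\min(1,L\tau).\tag{5.5}$$

Thus $\sum_La_{N,L}\lesssim(N\tau)^{\delta_0/2}$. This suffices when $N\le\tau^{-3/4}$.

For $N>\tau^{-3/4}$ we claim that

$$\big\||v|^{p-1}P_Ng\big\|_{L^1(I_\tau;L^2)}\lesssim\tau^{\delta/8}.\tag{5.6}$$

Put $A=\tau^{-1/2+\delta/8}$. As $|v|^{p-1}\lesssim\rho^{-2}$, the region $|x|>1/A$ contributes $O(\tau A^2)=O(\tau^{\delta/4})$.

For the region $|x|\le1/A$, let $g_A$ be the free solution with $g_A(0,0)=1$ whose initial Fourier transform is a multiple of the indicator of $\{|\xi|\le A/4\}$. Then $\|g_A\|_Y\lesssim A^{-d/2}$, and $|g_A|\ge\frac12$ for $|x|\le1/A$ and $0\le t\le\tau$. Lemma 7 gives

$$\|P_Ng\|_{L^2(I_\tau\times\{|x|\le1/A\})}\lesssim A^{-1}\tau^{\delta/4}.$$

So this region contributes $O(\tau^{-1/2}A^{-1}\tau^{\delta/4})=O(\tau^{\delta/8})$. This proves (5.6).

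By (5.6), $a_{N,L}\lesssim(N/L)^{s_c}\tau^{\delta/8}$. Take the minimum with (5.5) and sum over $L$. ∎

## 6. The linearized equation on $M$

Let $\beta\in(0,1)$ be admissible in Proposition 6. Let $X$ be the Banach space of functions $w\in C((0,T];L^2(M))$ with

$$\|w\|_X=\sup_{0<\tau\le T}\tau^{-\beta}\|w\|_{S(I_\tau)}<\infty.$$

Put $\mathcal If=-i\int_0^te^{i(t-t')\Delta}f\,dt'$. Summing (5.2) over the intervals $I_{2^{-j}\tau}$, $j\ge0$, gives

$$\|\mathcal If\|_X\lesssim\sup_{0<\tau\le T}\tau^{-\beta}\|f\|_{S'(I_\tau)}.\tag{6.1}$$

In particular, $\mathcal L=1-\mathcal IW$ is bounded on $X$.

**Proposition 10.** *For small $T$, the operator $\mathcal L$ has a real-linear right inverse $\mathcal R$, bounded uniformly in $T$. Moreover, $\ker\mathcal L\ne\{0\}$.*

*Proof.* **Transplanting a Euclidean solution.** Suppose that $\|h\|_X\le1$, and that $\phi$ solves

$$(i\partial_t+\Delta)\phi=V\phi+Wh\quad\text{on }(0,T]\times\mathbb R^d,\qquad\|\phi(t)\|_{\dot B}\lesssim t^\beta.$$

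On $M$, define

$$w=h+\mathcal I\big(\chi(V\phi+Wh)\big),\qquad e=w-h-\chi\phi.$$

Lemma 5 and (6.1) give $\|w\|_X\lesssim1$, and hence $\|e(t)\|_B\lesssim t^\beta$.

We also have $e=-\mathcal I[\Delta,\chi]\phi$, where $[\Delta,\chi]\phi=2\nabla\cdot(\phi\nabla\chi)-\phi\Delta\chi$. This commutator loses one derivative. Therefore

$$N^{s_c}\|P_Ne(t)\|_2\lesssim t^\beta\min(1,Nt).\tag{6.2}$$

A direct computation gives

$$\mathcal Lw-h=\mathcal I\big((\chi-1)Wh+(\chi-\chi^p)V\phi-We\big).$$

The coefficients in the first two terms are supported away from $0$, so the second part of Lemma 5 applies to them. Lemma 9 and (6.2) apply to the third term. Hence

$$\|\mathcal Lw-h\|_X\lesssim T^c.\tag{6.3}$$

**The right inverse.** Given $h$, take $\phi$ from Proposition 6 with $f=Wh$, and set $\mathcal R_0h=w$. By (6.3), $\|\mathcal L\mathcal R_0-1\|\lesssim T^c$. So $\mathcal R=\mathcal R_0(\mathcal L\mathcal R_0)^{-1}$ is a uniformly bounded right inverse.

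**The kernel.** Take $h=0$ and $\phi=T^{\beta-\sigma}\phi_*$. This is allowed because $\|\phi_*(t)\|_{\dot B}\lesssim t^\sigma$ and $\sigma>\beta$. The resulting function $w_*$ satisfies $\|\mathcal Lw_*\|_X\lesssim T^c$. We show that $\|w_*\|_X\gtrsim1$.

Choose $\vartheta\in C_c^\infty$ with $\langle\Psi,\vartheta\rangle=1$, and put $\vartheta_T=T^{(\alpha-d)/2}\vartheta(\cdot/\sqrt T)$. For small $T$,

$$|\langle\chi\phi(T),\vartheta_T\rangle|=T^\beta.$$

Since $\|\vartheta_T\|_1\lesssim T^{\alpha/2}$ and $\|\vartheta_T\|_2\lesssim T^{-s_c/2}$, every $g$ satisfies

$$|\langle g,\vartheta_T\rangle|\lesssim\sum_N\min\big((N\sqrt T)^\alpha,(N\sqrt T)^{-s_c}\big)\,N^{s_c}\|P_Ng\|_2.$$

For $g=w_*(T)$ the right side is $O(T^\beta\|w_*\|_X)$. For $g=e(T)$ it is $O(T^{\beta+c})$, by (6.2). Since $\chi\phi=w_*-e$, we conclude that $\|w_*\|_X\gtrsim1$.

Therefore $w_*-\mathcal R\mathcal Lw_*$ is a nonzero element of $\ker\mathcal L$ for small $T$. ∎

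## 7. Proof of Theorem 1

### The approximate solution

Take $c_*$ and $\gamma$ from Theorem 3, and define

$$u_{\rm app}=e^{it\Delta}u_0+\mathcal I(\chi F(U)),\qquad z=u_{\rm app}-v.$$

**Lemma 11.** *We have $u_{\rm app}\in S([0,1])$. For $0<\tau\le1$,*

$$\|v\|_{S(I_\tau)}+\|z\|_{S(I_\tau)}\lesssim1,\qquad\|z\|_{Z_\tau}\lesssim\tau^c.$$

*Proof.* **Data and source.** Let $q\le2$ be close to $2$, and put $s_q=d/q-\alpha$. Split $u_0-\psi$ smoothly at $|x|\sim1/N$. Estimate the inner part in $L^q$ and the outer part in $\dot W^{m,q}$. This gives

$$N^{s_q}\|P_N(u_0-\psi)\|_q\lesssim1.\tag{7.1}$$

For $|j-s_c|\le1$, (1.2) gives

$$|\nabla^j(\chi F(U))|\lesssim t^{-(\alpha+2+j)/2}\langle x/\sqrt t\rangle^{-d/2-1}.$$

Hence $\|\nabla^j(\chi F(U))\|_q\lesssim t^{-1+(s_q-j)/2}$. Apply this with $j=\lceil s_c\rceil-1$ and $j=m$, using Poincaré's inequality when $N=1$. We obtain

$$N^{s_q}\|P_N(\chi F(U(t)))\|_q\lesssim t^{-1}\min\big(N^2t,(N^2t)^{-1}\big)^c.\tag{7.2}$$

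The time integral of the right side is bounded uniformly in $N$. Taking $q=2$ and using (5.1), we get $u_{\rm app}\in S([0,1])$.

**The $S$ bounds.** By dominated convergence, $v(t)\to u_0-\psi$ in $L^2$ as $t\downarrow0$. Thus

$$z=e^{it\Delta}\psi-\mathcal I[\Delta,\chi]U.$$

For integers $j\ge s_c$, (1.2) gives

$$N^{s_c}\|P_N[\Delta,\chi]U(t)\|_2\lesssim t^{-1}(Nt)^{1+s_c-j}.\tag{7.3}$$

For $j=\lceil s_c\rceil$ the exponent $1+s_c-j$ is positive, so

$$N^{s_c}\|P_N(z-e^{it\Delta}\psi)\|_{Y(I_\tau)}\lesssim(N\tau)^{1+s_c-\lceil s_c\rceil}.\tag{7.4}$$

This bounds $z$, and hence $v$, at frequencies $N\le1/\tau$.

For $N>1/\tau$ take $j=m+1$. By (1.2), $\|\nabla^jv(\tau)\|_2\lesssim\tau^{s_c-j}$, so $N^{s_c}\|P_Nv(\tau)\|_2\lesssim1$. Then (5.1), (7.2) and (7.3) give $N^{s_c}\|P_Nv\|_{Y(I_\tau)}\lesssim1$. This bounds $v$, and hence $z$, at the remaining frequencies.

**The $Z_\tau$ bound.** The smooth term $e^{it\Delta}\psi$ contributes $O(\tau^c)$. For $N\le\tau^{-3/4}$, use (7.4) and Bernstein's inequality.

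Now let $N>\tau^{-3/4}$ and $t\in I_\tau$. First,

$$N^{-\alpha}\|P_Nv(t)\|_\infty\lesssim(N^2\tau)^{-\alpha/2}\le\tau^{\alpha/4}.$$

It remains to estimate $u_{\rm app}-e^{it\Delta}\psi$. Let $K_N(t')$ be the convolution kernel of $e^{it'\Delta}P_{\le4N}$. Apply van der Corput's second derivative test in one coordinate and the trivial bound in the others. For $t'\sim\tau$ this gives

$$\|K_N(t')\|_\infty\lesssim N^{d-1}\big(N\tau^{1/2}+\tau^{-1/2}\big)\lesssim N^d\tau^{1/4}.$$

Also $\|K_N(t')\|_2\lesssim N^{d/2}$. Fixing $q<2$ close to $2$, we get $\|K_N(t')\|_{q'}\lesssim N^{d/q}\tau^c$.

Use this kernel bound for the data and for source times in $(0,t/2)$. Use Bernstein's inequality for source times in $(t/2,t)$. Then (7.1) and (7.2) give

$$N^{-\alpha}\|P_N(u_{\rm app}(t)-e^{it\Delta}\psi)\|_\infty\lesssim\tau^c+(N^2\tau)^{-c}\lesssim\tau^{c/2}.\qquad∎$$

### A continuum of solutions

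The function $u=u_{\rm app}+w$ solves (1.1) if

$$\mathcal Lw=\mathcal I\mathcal G(w),\qquad\mathcal G(w)=F(v+z+w)-\chi F(U)-F'(v)w.\tag{7.5}$$

We have

$$\mathcal G(0)=\big(F(v+z)-F(v)\big)+(\chi^p-\chi)F(U).$$

Every monomial in the first term contains $z$ or $\bar z$, so Lemmas 8 and 11 apply to it. By (1.2), the second term is $O(t^{s_c-\lceil s_c\rceil})$ in $H^{\lceil s_c\rceil}\subset B$. Hence, for some $c_0>0$ independent of $\beta$,

$$\|\mathcal G(0)\|_{S'(I_\tau)}\lesssim\tau^{c_0}.$$

Now fix an admissible $\beta<\min(c_0,1)$. Let $w_0,w_1$ lie in the unit ball of $X$, and put $w_\theta=(1-\theta)w_0+\theta w_1$. Then

$$\mathcal G(w_1)-\mathcal G(w_0)=\int_0^1\big(F'(v+z+w_\theta)-F'(v)\big)(w_1-w_0)\,d\theta.$$

Every monomial here contains $z+w_\theta$ or its conjugate, whose $Z_\tau$ norm is $O(\tau^c+\tau^\beta)$. So Lemma 8 and (6.1) give

$$\|\mathcal I\mathcal G(0)\|_X\lesssim T^{c_0-\beta},\qquad\|\mathcal I\mathcal G(w_1)-\mathcal I\mathcal G(w_0)\|_X\lesssim T^c\|w_1-w_0\|_X.$$

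By Proposition 10, choose $k\in\ker\mathcal L$ with $\|k\|_X=1$. For small $T$ and every $\eta\in[-\frac12,\frac12]$, the map

$$w\mapsto\eta k+\mathcal R\mathcal I\mathcal G(w)$$

is a contraction of the closed unit ball of $X$. Its fixed point $w^\eta$ solves (7.5). The fixed points are pairwise distinct, because $w^\eta$ determines $\eta k=w^\eta-\mathcal R\mathcal I\mathcal G(w^\eta)$.

Let $u=u_{\rm app}+w^\eta$. Since $\|w^\eta(t)\|_B\lesssim t^\beta$, we have $u(0)=u_0$. Summing over dyadic time intervals gives $u\in S([0,T])$, and each $P_Nu$ lies in $C([0,T];L^2)$. Hence $u$ belongs to the class stated in Theorem 1.

### Conservation laws

Put $u_N=P_{\le N}u$. Since $u\in L^{p+1}_{t,x}$,

$$\frac d{dt}\|u_N\|_2^2=2\operatorname{Im}\int F(u)\,\overline{P_{\le N}^2u}\ \longrightarrow\ 0\quad\text{in }L^1(0,T).$$

So mass is conserved.

This also shows that $c_*\ne0$. Otherwise, taking $\psi=0$, all the distinct solutions would vanish. Multiplying $Q$ and $\Psi$ by a constant phase, we may assume $c_*>0$.

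Finally let $s_c>1$, that is, $d>2+2\alpha$. For $s$ close to $s_c$ we have $H^s\subset H^1\cap L^{p+1}$, so $u$ is continuous in the energy space. With $e_N=P_{\le N}F(u)-F(u_N)$,

$$\Big|\frac d{dt}E(u_N)\Big|\le|\langle\nabla u_N,\nabla e_N\rangle|+|\langle F(u_N),e_N\rangle|.$$

Since $2p<(d+2)/\alpha$, we have $u\in L^{2p}_{t,x}$. So the second term tends to $0$ in $L^1(0,T)$.

For the first term, choose $q$ with $q_*<q<(d+2)/(1+\alpha)$. By (5.4), $\nabla u\in L^q_{t,x}$ and $|u|^{p-1}\in L^{q/(q-2)}_{t,x}$. Hence $\nabla e_N\to0$ in $L^{q'}_{t,x}$, and the first term also tends to $0$ in $L^1(0,T)$.

Letting $N\to\infty$ gives $E(u(t))=E(u_0)$ on $[0,T]$. This completes the proof of Theorem 1. ∎
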